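\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hm}{\mathrm{H}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\RH}{\mathrm{RH}}
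\newcommand{\W}{\mathrm{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Non--tautological hyperelliptic cycles]{Non--tautological hyperelliptic cycles on moduli spaces of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hcal_g \subset \Acal_g$ be the closure of the locus of hyperelliptic Jacobians in the moduli space of principally polarised abelian varieties. We prove that, for $g = 6$ and for all $g \ge 8$, the class $[\Hcal_g]$ is not a polynomial in the $\lambda$--classes, either in cohomology or in the Chow ring. Its cohomology class is known to be tautological for $g \le 5$, so only $g = 7$ is left open. Our obstruction is a polynomial in two variables, obtained by intersecting a cycle of dimension $2g - 2$ with the boundary in torus rank two. It is well defined in a quotient whose dimension is that of the space of cusp forms of weight $2g$. Along the way, we show that the products $\Hcal_i \times \Hcal_{g - i}$ are non--tautological in the same range.
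\end{abstract}

\maketitle

\section{Introduction}

In \cite{vdG}, van der Geer introduced and computed the tautological ring of the moduli space $\Acal_g$ of principally polarised abelian varieties of dimension $g$. This is the $\QQ$--subalgebra $\R^\bullet(\Acal_g) \subset \CH^\bullet(\Acal_g)$ generated by the Chern classes $\lambda_i$ of the Hodge bundle. We write $\RH^\bullet(\Acal_g)$ for its image in cohomology.

\vskip 0.5em
Which subvarieties of $\Acal_g$ have tautological class is a harder question, on which progress is recent:
\begin{itemize}[label=--]
    \item For $g \le 5$, every algebraic class is tautological in cohomology. This is deduced in \cite[Proposition 7]{COP} from results of Hulek, Tommasi and Ta\"ibi in \cite{HT}.
    \item Canning, Oprea and Pandharipande show in \cite{COP} that $[\Acal_1 \times \Acal_5]$ is not tautological.
    \item Iribar L\'opez proves the same for $[\Acal_1 \times \Acal_{g - 1}] \in \CH^\bullet(\Acal_g)$ when $g = 12$ or $g \ge 16$ is even in \cite{IL}.
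    \item Greer and Lian in \cite{GL}, and Garc\'ia, Greer and Iribar L\'opez in \cite{GGI}, relate the loci of abelian varieties containing an elliptic curve to modular forms of weight $2g$.
\end{itemize}
These examples are Noether--Lefschetz cycles of codimension $g - 1$, and the proofs in \cite{COP} and \cite{IL} go through the Torelli pullback to the moduli space of curves.

\vskip 0.5em
The question is older for loci of Jacobians. When Faber computed the tautological projection of the Torelli locus in \cite{Faber}, he expected the class itself to be non--tautological for large $g$ and noted the lack of any method to decide this; see also \cite[Question C]{CMOP}. Len, Molcho and Nabijou \cite{LMN} have since given an algorithm for the projections of many other loci of Jacobians and Prym varieties, and have tabulated those of the hyperelliptic locus. Such a computation determines a class only when the class is tautological.

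\vskip 0.5em
This paper treats the hyperelliptic case of the problem. We denote by $\Hcal_g \subset \Acal_g$ the closure of the locus of Jacobians of smooth hyperelliptic curves, with $\Hcal_1 := \Acal_1$. It has dimension $2g - 1$.

\begin{theorem}\label{thm: main}
    Let $g = 6$ or $g \ge 8$. Then $[\Hcal_g] \notin \RH^\bullet(\Acal_g)$.
\end{theorem}

It follows that $[\Hcal_g] \notin \R^\bullet(\Acal_g)$, and that the closure of $\Hcal_g$ is non--tautological in every toroidal compactification. The proof passes through the decomposable hyperelliptic Jacobians, about which we show the following.

\begin{theorem}\label{thm: products}
    Let $g = 6$ or $g \ge 8$. None of the classes $[\Hcal_i \times \Hcal_{g - i}]$, for $1 \le i \le g - 1$, lies in $\RH^\bullet(\Acal_g)$. Modulo $\RH^\bullet(\Acal_g)$, they span a vector space of dimension at least $\dim \Scal_{2g}$, where $\Scal_{2g}$ is the space of cusp forms of weight $2g$ for $\SL(2, \ZZ)$.
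\end{theorem}

To our knowledge, $[\Hcal_g]$ was not previously known to be non--tautological for any $g$. The resulting picture is summarised in Table \ref{table}. We do not decide the case $g = 7$, where our obstruction takes values in the zero vector space.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
The genus $g$ & $g \le 5$ & $g = 6$ & $g = 7$ & $g \ge 8$ \\ \hline
$\dim \Scal_{2g}$ & $0$ & $1$ & $0$ & $\ge 1$ \\ \hline
Is $[\Hcal_g]$ in $\RH^\bullet(\Acal_g)$? & yes & no & open & no \\ \hline
\end{tabular}
\vskip 0.5em
\caption{The cohomology class of the hyperelliptic locus}
\label{table}
\end{table}

Theorem \ref{thm: main} contrasts with the situation on $\ol\Mcal_g$, where the hyperelliptic locus is tautological in every genus by \cite{FP05}. It also has a consequence for equations. The divisor $\Hcal_3$ is the zero set of the product of the even theta constants, and nothing similar happens in high genus, at any level.

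\begin{corollary}\label{cor: ci}
    Let $g = 6$ or $g \ge 8$, and let $c = \binom{g - 1}{2}$ be the codimension of $\Hcal_g$. For every level $N$, no non--empty union of irreducible components of the preimage of $\Hcal_g$ in $\Acal_g(N)$ is the common zero set of $c$ Siegel modular forms.
\end{corollary}

A few words on the method are in order. For $g \ge 6$, the codimension of $\Hcal_g$ exceeds the top degree $2g - 3$ of the tautological ring of the moduli space of curves of compact type, so the approach of \cite{COP} is not available. We borrow instead the strategy of Graber and Pandharipande \cite{GP}, who detect non--tautological classes on $\ol\Mcal_{g, n}$ by restricting them to boundary strata which carry cusp forms. On $\Acal_g$, the cusp forms come from the group $\GL(2, \ZZ)$ acting on the boundary in torus rank two. Intersecting with this part of the boundary attaches a polynomial in two variables to each cycle of dimension $2g - 2$. Changing the extension of the cycle to the boundary changes the polynomial by a relation of Eichler--Shimura type, and tautological classes give zero. The polynomial of $\lambda_1 \cdot [\Hcal_g]$ can be computed exactly, and we show that it is not such a relation.

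\subsection{Structure of the paper}

Section \ref{section: preliminaries} collects the known results which we use, on the boundary of $\Acal_g$ and on hyperelliptic curves. Section \ref{section: polynomials} is elementary: it introduces the space in which the obstruction lives and proves that certain polynomials are non--zero in it. In Section \ref{section: proofs}, we construct the obstruction, evaluate it on products, and deduce the results stated above.

\subsection{Notation}

We work over $\CC$, with Deligne--Mumford stacks and with rational coefficients.
\begin{itemize}
    \item $\Xcal_g \to \Acal_g$: The universal abelian variety. Its fibre square is $\Xcal_g^2$, and $\Acal_0$ is a point.
    \item $\Acal_g'$: The locus of torus rank at most two in the perfect cone compactification.
    \item $\pi : \Acal_i \times \Acal_j \to \Acal_{i + j}$: The product map. We put $[\Hcal_i \times \Hcal_j] := \pi_*([\Hcal_i] \times [\Hcal_j])$.
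    \item $B_k$ and $B_k(t)$: The Bernoulli numbers and polynomials, with $B_1 = -\frac12$.
    \item $n := g - 2$ and $w := 2g - 2$, whenever $g$ is fixed.
\end{itemize}

\section{Preliminaries}\label{section: preliminaries}

We first recall how to integrate over the non--compact space $\Acal_g$. We then describe the part of the boundary that we need, and two formulas for hyperelliptic curves.

\subsection{Pure classes}

For a smooth stack $Y$ of dimension $N$, let $\W_d(Y) \subset \Hm^{2N - 2d}(Y)$ be the subspace of weight $2N - 2d$. It is the lowest weight part of the Borel--Moore homology group of degree $2d$, and it contains the classes of algebraic cycles of dimension $d$. These groups admit pullbacks, proper pushforwards, and products with algebraic classes. If $Z \subset Y$ is closed and $\widetilde Z \to Z$ is proper and surjective with $\widetilde Z$ smooth, then by \cite[\S 8.2]{Deligne} the sequence
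\begin{align}\label{eq: excision}
\W_d(\widetilde Z) \longrightarrow \W_d(Y) \longrightarrow \W_d(Y \setminus Z) \longrightarrow 0
\end{align}
is exact.

\begin{theorem}[{\cite[Theorem 3 and Section 2]{CMOP}}]\label{thm: vanishing}
    On a toroidal compactification of $\Acal_g$, the class $\lambda_g$ vanishes on the boundary, and $\lambda_{g - 1}$ vanishes on the locus of torus rank at least two.
\end{theorem}

Let $\widetilde\Acal_g$ be a smooth compactification of $\Acal_g$ which dominates a toroidal one. By Theorem \ref{thm: vanishing} and (\ref{eq: excision}), the evaluation
\[
\epsilon_g : \W_g(\Acal_g) \to \QQ, \qquad \gamma \mapsto \int_{\widetilde\Acal_g} \widetilde\gamma \cdot \lambda_g
\]
does not depend on the pure extension $\widetilde\gamma$ of $\gamma$, nor on $\widetilde\Acal_g$.

\vskip 0.5em
It can be computed on any family. Suppose that a smooth proper stack $Y$ carries a semi--abelian scheme which is a principally polarised abelian scheme over a dense open $Y^\circ$, and that the classifying map $f : Y^\circ \to \Acal_g$ is proper. Then $\epsilon_g(f_*(\gamma|_{Y^\circ})) = \int_Y \gamma \cdot \lambda_g$. To see this, resolve the rational map $Y \dashrightarrow \widetilde\Acal_g$ and use the uniqueness of semi--abelian extensions \cite[I.2.7]{FC}. Taking $Y = \widetilde\Acal_i \times \widetilde\Acal_j$ gives
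\begin{align}\label{eq: multiplicative}
\epsilon_{i + j}\bigl(\pi_*(\gamma_1 \times \gamma_2)\bigr) = \epsilon_i(\gamma_1)\,\epsilon_j(\gamma_2) \qquad \text{for } \gamma_1 \in \W_i(\Acal_i),\ \gamma_2 \in \W_j(\Acal_j).
\end{align}

\subsection{The boundary in torus rank at most two}\label{subsection: boundary}

Let $\theta \in \CH^1(\Xcal_g)$ be the class of the symmetric principal polarisation, trivialised along the zero section. By \cite{DM}, see also \cite{GZ}, we have
\begin{align}\label{eq: theta}
\theta^{g + 1} = 0, \qquad \frac{\theta^g}{g!} = [\text{zero section}].
\end{align}

The stack $\Acal_g'$ is smooth and its boundary $D$ has normal crossings. The description of $D$ given below is taken from \cite{AMRT} and \cite[Chapter IV]{FC}; see \cite{EGH} for intersection theory in this setting.

\vskip 0.5em
At a point of $D$, the monodromy around a branch of $D$ is a quadratic form $\ell^2$, where $\ell$ is a primitive linear form on the character lattice of the torus part. An \textit{orientation} of the branch is a choice of the sign of $\ell$. The points of torus rank one, together with an orientation of their branch, form the stack $\Xcal_{g - 1}$. The map $\Xcal_{g - 1} \to \Acal_g'$ sends a point of $B \cong B^\vee$ to the corresponding extension of $B$ by $\GG_m$. Restricting it to the zero section gives
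\[
o_g : \Acal_{g - 1} \to \Acal_g', \qquad B \mapsto \GG_m \times B,
\]
which has degree two onto its image.

\begin{theorem}[{Ekedahl--van der Geer, \cite[Theorem 1.1]{EvdG}}]\label{thm: EvdG}
    In the Chow ring of the locus of torus rank at most one, $\lambda_g = \frac{|B_{2g}|}{4g}\, o_{g*}[\Acal_{g - 1}]$.
\end{theorem}

We turn to torus rank two, where the abelian part has dimension $n = g - 2$. For $v = (x, y) \in \ZZ^2$, let $\theta_v \in \CH^1(\Xcal_n^2)$ be the pullback of $\theta$ under $(u_1, u_2) \mapsto xu_1 + yu_2$. It is a quadratic form in $v$ with coefficients in $\CH^1(\Xcal_n^2)$.

\vskip 0.5em
Let $\Sigma$ be the perfect cone fan of binary quadratic forms. Its rays are spanned by the squares $\ell^2$ of primitive linear forms on $\ZZ^2$. Its maximal cones are $\langle \ell_1^2, \ell_2^2, \ell_3^2\rangle$, where $(\ell_1, \ell_2)$ is a basis and $\ell_1 + \ell_2 + \ell_3 = 0$. The cone $\tau := \langle x^2, y^2\rangle$ is a face of exactly two of them,
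\[
\sigma_\pm := \langle x^2, y^2, (x \pm y)^2 \rangle.
\]
There is a toric bundle $\Ycal \to \Xcal_n^2$ with fan $\Sigma$. We write $D_\ell$ for the divisor of the ray $\ell^2$ and $V(\sigma)$ for the closed stratum of a cone $\sigma$. If $\dim \sigma \ge 2$, then $V(\sigma)$ is either $\Xcal_n^2$ or a $\PP^1$--bundle over it, so the projection $q_\sigma : V(\sigma) \to \Acal_n$ is proper. The following properties hold.
\begin{enumerate}[label=(\alph*)]
    \item The group $\GL(2, \ZZ)$ acts on $\Ycal$ over $\Acal_n$, compatibly with its action on $\Sigma$ and on the classes $\theta_v$. An analytic neighbourhood of $\bigcup_{\dim \sigma \ge 2} V(\sigma)$ has a $\GL(2, \ZZ)$--invariant \'etale map to $\Acal_g'$, under which $D$ pulls back to $\sum_\ell D_\ell$. It restricts to morphisms $\iota_\sigma : V(\sigma) \to \Acal_g'$.
    \item The morphism $\iota_\tau$ identifies $V(\tau)$ with the stack of points of $\Acal_g'$ together with an ordered pair of distinct oriented branches of $D$. The semi--abelian variety at a point over $(B; u_1, u_2) \in \Xcal_n^2$ is the extension of $B$ by $\GG_m^2$ with classes $u_1$ and $u_2$.
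    \item For each $v \in \ZZ^2$, the divisor $\sum_\ell \ell(v)^2 D_\ell$ is the divisor of a rational section of a line bundle with class $-2\theta_v$.
\end{enumerate}
The only divisors $D_\ell$ which meet $V(\tau)$ are those with $\ell = x,\ y,\ x + y,\ x - y$. Denote the restrictions of their classes to $V(\tau)$ by $D_1, D_2, D_+, D_-$. Thus $D_\pm = [V(\sigma_\pm)]$, and (c) becomes
\begin{align}\label{eq: linear relation}
x^2 D_1 + y^2 D_2 + (x + y)^2 D_+ + (x - y)^2 D_- = -2\theta_v \quad \text{in } \CH^1(V(\tau)).
\end{align}

\subsection{Hyperelliptic classes}

Let $\ol\Adm_g$ be the stack of admissible double covers of genus zero curves with $2g + 2$ ordered branch points. It has degree $\frac12$ over its coarse space $\ol\Mcal_{0, 2g + 2}$. A cover has compact Jacobian exactly when every node of its base splits the markings into two sets of odd size. This condition defines an open subset $N_g \subset \ol\Mcal_{0, 2g + 2}$, and the part of $\ol\Adm_g$ over $N_g$ maps properly to $\Acal_g$. We let $h_g \in \CH_{2g - 1}(\Acal_g)$ be the pushforward of its fundamental class, so that
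\[
h_1 = 6\,[\Hcal_1], \qquad h_g = (2g + 2)!\,[\Hcal_g] \quad \text{for } g \ge 2.
\]

\begin{theorem}[{Faber--Pandharipande, \cite{FP00}}]\label{thm: FP}
    For all $g \ge 1$,
    \[
    \epsilon_g(\lambda_{g - 1} \cdot h_g) = \int_{\ol\Adm_g} \lambda_g\lambda_{g - 1} = \frac{(4^g - 1)\,|B_{2g}|}{2g}.
    \]
\end{theorem}

The second formula is a restatement of a relation of Cornalba and Harris.

\begin{lemma}\label{lem: CH}
    For $g \ge 2$, the following holds in $\CH_{2g - 2}(\Acal_g)$, the sum being over $i, j \ge 1$:
    \[
    \lambda_1 \cdot h_g = \frac{1}{2(2g + 1)} \sum_{i + j = g} ij \binom{2g + 2}{2i + 1}\, \pi_*(h_i \times h_j).
    \]
\end{lemma}
\begin{proof}
    By \cite[Proposition 4.7]{CH}, on hyperelliptic curves of compact type we have $(2g + 1)\lambda_1 = \sum_{i \le g/2} i(g - i)\delta_i$. Let $\Delta_S \subset N_g$ be the divisor of an unordered partition $\{S, S^c\}$ of the markings with $\#S = 2i + 1$ and $\#S^c = 2j + 1$. The smoothing parameter of the node of the base is the square of that of the cover. Hence, on $N_g$,
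    \[
    \lambda_1 = \sum_{\{S, S^c\}} \frac{ij}{2(2g + 1)}\,[\Delta_S].
    \]
    Identify the Chow groups of each stack with those of its coarse space by pushforward. Then $[N_g]$ pushes forward to $2h_g$, and $\Delta_S \cong N_i \times N_j$ pushes forward to $\pi_*(2h_i \times 2h_j)$. Summing over the subsets $S$ counts each partition twice, which gives the formula.
\end{proof}

\section{Period Polynomials}\label{section: polynomials}

\subsection{The space \texorpdfstring{$Q_g$}{Qg}}

Fix $g \ge 3$ and recall that $w = 2g - 2$.

\begin{definition}
    Let $P_g$ be the space of homogeneous polynomials $r \in \QQ[x, y]$ of degree $w$ which are symmetric and odd in each variable. Call a homogeneous polynomial $p(x, y)$ of degree $w$ \textit{hexagonal} if it is invariant under all permutations of the triple $(x, y, -x-y)$. We set
    \[
    C_g := \{p(x, y) - p(x, -y) \colon p \text{ hexagonal}\} \subset P_g, \qquad Q_g := P_g / C_g.
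    \]
\end{definition}

A basis of $P_g$ is given by the polynomials
\[
M_{i, j} := x^{2i - 1}y^{2j - 1} + x^{2j - 1}y^{2i - 1}, \qquad i + j = g,\quad 1 \le i \le j.
\]
The space $Q_g$ is familiar from the Eichler--Shimura theory of odd periods of cusp forms, and the functional $\Lambda$ below is modelled on the rational periods of Kohnen and Zagier; see \cite{KZ} and \cite{GKZ}. We prove directly the little that we need.

\begin{lemma}\label{lem: Q}
    The dimension of $Q_g$ equals $\dim \Scal_{2g}$. For $g \ge 6$, the linear form
    \[
    \Lambda\Bigl(\sum_{m \text{ odd}} r_m x^m y^{w - m}\Bigr) := \sum_{m \text{ odd}} mB_{m - 1}\, r_m - \frac{w - 1}{6}\, r_1 - \frac{2}{w - 2}\, r_3
    \]
    on $P_g$ vanishes on $C_g$.
\end{lemma}
\begin{proof}
    Let $p$ be hexagonal, $r := p(x, y) - p(x, -y)$ and $f(t) := p(t, 1)$. As $w$ is even, $p(t, -1) = p(1 - t, -1) = f(t - 1)$. Therefore $f(t) - f(t - 1) = r(t, 1)$, and
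    \begin{align}\label{eq: Bernoulli sum}
    f(t) = \text{constant} + \sum_{m \text{ odd}} r_m \frac{B_{m + 1}(t + 1)}{m + 1}.
    \end{align}
    If $r = 0$, then $p$ is a multiple of $y^w$, hence zero by symmetry. So $C_g$ is isomorphic to the space of hexagonal polynomials. These are the polynomials of degree $w$ in $x^2 + xy + y^2$ and $x^2y^2(x + y)^2$, whence
    \[
    \dim Q_g = \Bigl\lfloor \frac{g}{2} \Bigr\rfloor - \Bigl\lfloor \frac{g - 1}{3} \Bigr\rfloor - 1.
    \]
    This is $\lfloor g/6 \rfloor - 1$ if $g \equiv 1 \pmod 6$ and $\lfloor g/6 \rfloor$ otherwise, which is $\dim \Scal_{2g}$.

    \vskip 0.5em
    By (\ref{eq: Bernoulli sum}), the coefficients of $t^2$ and $t^{w - 2}$ in $f$ are, respectively,
    \[
    \frac12 \sum_{m \text{ odd}} mB_{m - 1}\, r_m \qquad \text{and} \qquad \frac{w - 1}{12}\, r_{w - 1} + \frac{1}{w - 2}\, r_{w - 3}.
    \]
    They are equal because $p$ is symmetric. Since $r_{w - m} = r_m$, this says that $\Lambda(r) = 0$.
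\end{proof}

\subsection{Two non--vanishing statements}

The hyperelliptic locus will lead us to the polynomial
\[
F_g := \sum_{i + j = g} \binom{w}{2i - 1}\, \alpha_i\, \alpha_j\; x^{2i - 1}y^{2j - 1} \in P_g, \qquad \alpha_i := \frac{4^i - 1}{2i + 1},
\]
where the sum runs over $i, j \ge 1$.

\begin{theorem}\label{thm: non-vanishing}
    Let $g = 6$ or $g \ge 8$.
    \begin{enumerate}[label=$\roman*)$]
        \item Every $M_{i, j}$ is non--zero in $Q_g$.
        \item The polynomial $F_g$ is non--zero in $Q_g$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    In both cases we show that $\Lambda$ does not vanish. Put $b_m := mB_{m - 1}$. For $m = 1, 3, \dots, 15$, these numbers are
    \[
    1,\quad \tfrac12,\quad -\tfrac16,\quad \tfrac16,\quad -\tfrac{3}{10},\quad \tfrac56,\quad -\tfrac{691}{210},\quad \tfrac{35}{2},
    \]
    and $|b_m|$ is strictly increasing for odd $m \ge 7$. We have $w = 10$ or $w \ge 14$.

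    \vskip 0.5em
    For $i)$, let $m = 2i - 1 \le w/2$. If $m \ge 5$, then $\Lambda(M_{i, j}) = b_m + b_{w - m}$. This vanishes only for $(m, w - m) = (5, 7)$, which is excluded. If $m = 3$, then $\Lambda(M_{i, j}) = \frac12 - \frac{2}{w - 2} + b_{w - 3}$. This equals $\frac{5}{12}$ for $w = 10$ and $\frac76$ for $w = 14$, and it is non--zero for $w \ge 16$ because then $|b_{w - 3}| > 3$. If $m = 1$, then $\Lambda(M_{i, j}) = 1 + (w - 1)(B_{w - 2} - \frac16)$. This equals $-\frac45$ for $w = 10$, and it is non--zero for $w \ge 14$ because then $|B_{w - 2} - \frac16| > \frac25$.

    \vskip 0.5em
    We now prove $ii)$. The numbers $\alpha_1, \dots, \alpha_8$ are $1, 3, 9, \frac{85}{3}, 93, 315, \frac{5461}{5}, 3855$. Grouping the terms of index $m$ and $w - m$, we find
    \begin{align*}
    \Lambda(F_6) &= -\tfrac45 \cdot 930 + \tfrac{5}{12} \cdot 10200 - \tfrac16 \cdot 20412 = 104,\\
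    \Lambda(F_8) &= -\tfrac{156}{35} \cdot \tfrac{76454}{5} + \tfrac76 \cdot 343980 - \tfrac{7}{15} \cdot 1675674 + \tfrac16 \cdot \tfrac{8265400}{3} = \tfrac{2331992}{225},\\
    \Lambda(F_9) &= 16 \cdot 61680 - \tfrac{44}{15} \cdot 1834896 + \tfrac23 \cdot 12383280 - \tfrac{2}{15} \cdot 30144400 = -\tfrac{2388224}{15}.
    \end{align*}
    Assume from now on that $g \ge 10$, so $w \ge 18$. We split $\Lambda(F_g)$ into a main term and two errors.

    \vskip 0.5em
    Let $\mu$ be the signed measure on $[0, 2]$ with density $-s/2$ on $[0, 1]$ and $s/2$ on $(1, 2]$. Its moments are $\int s^k\, d\mu = (2^{k + 1} - 1)/(k + 2)$, so that $\alpha_i = \int s^{2i - 1}\, d\mu$. For $s > 0$ and $t \ge 0$, we have
    \begin{align*}
    \sum_{m \text{ odd}} \binom{w}{m} b_m\, s^m t^{w - m} &= w\, s^w B_{w - 1}(t/s) + \tfrac12 w(w - 1)\, s^2 t^{w - 2}, \\
    s^w B_{w - 1}(t/s) &= s^w\, \ol B_{w - 1}(t/s) + (w - 1)\, s^2 \sum_{k \ge 1} (t - ks)_+^{w - 2}.
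    \end{align*}
    Here $\ol B_{w - 1}$ is the periodic Bernoulli function and $u_+ := \max(u, 0)$. Integrating against $d\mu(s)\, d\mu(t)$ gives $\Lambda(F_g) = T + E_1 + E_2$, where
    \begin{align*}
    T &:= w \iint s^w\, \ol B_{w - 1}(t/s)\, d\mu(s)\, d\mu(t),\\
    E_1 &:= \frac78 (w - 1)(2^{w - 1} - 1) - \frac{w(w - 1)(2^w - 1)}{6(w + 1)} - w(2^{w - 2} - 1),\\
    E_2 &:= w(w - 1) \iint s^2 \sum_{k \ge 1} (t - ks)_+^{w - 2}\, d\mu(s)\, d\mu(t).
    \end{align*}
    The last two summands of $E_1$ are the terms of $\Lambda$ involving $r_1$ and $r_3$ alone.

    \vskip 0.5em
    Expanding, $E_1 = 2^w\bigl(\frac{w - 5}{48} - \frac{1}{3(w + 1)}\bigr) + \kappa$ with $0 < \kappa < w$. Thus $0 < E_1 < 2^w w/48$. Comparison with an integral gives $\sum_{k \ge 1} (t - ks)_+^{w - 2} \le t^{w - 1}/((w - 1)s)$, so
    \[
    |E_2| \le w \int s\, d|\mu| \int t^{w - 1}\, d|\mu| = w \cdot \frac43 \cdot \frac{2^w}{w + 1}.
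    \]
    Altogether,
    \begin{align}\label{eq: errors}
    2^{-w}\,|E_1 + E_2| < \frac{w}{48} + \frac43.
    \end{align}

    To estimate $T$, we use the Fourier series
    \[
    \ol B_{w - 1}(u) = (-1)^{g - 1}\, \frac{2\,(w - 1)!}{(2\pi)^{w - 1}} \sum_{k \ge 1} \frac{\sin 2\pi k u}{k^{w - 1}}
    \]
    together with
    \[
    \int \sin(\omega t)\, d\mu(t) = -\frac{\varphi(\omega)}{\omega}, \qquad \varphi(\omega) := \cos 2\omega - \cos \omega - \frac{\sin 2\omega - 2 \sin \omega}{2\omega}.
    \]
    Writing $\Phi(\omega) := \sum_{k \ge 1} k^{-w} \varphi(k\omega)$, we obtain
    \[
    (-1)^g\, T = \frac{w!}{(2\pi)^w} \left( \int_1^2 - \int_0^1 \right) s^{w + 2}\, \Phi(2\pi/s)\, ds.
    \]
    For $\omega \ge \pi$ we have $|\varphi(\omega)| \le 2 + \frac{3}{2\pi}$, and hence $|\Phi(\omega)| \le \frac52$. For $\omega = \pi + \delta$ with $0 \le \delta \le \frac{\pi}{6}$,
    \[
    \varphi(\omega) = \cos 2\delta + \cos \delta - \frac{\sin 2\delta + 2 \sin \delta}{2\omega} \ge \frac{1 + \sqrt3}{2} - \frac{2 + \sqrt3}{4\pi} > 1.06,
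    \]
    and hence $\Phi(\omega) \ge 1$. In other words, $\Phi(2\pi/s) \ge 1$ for $\frac{12}{7} \le s \le 2$. It follows that
    \[
    (-1)^g\, T \ge \frac{w!}{(2\pi)^w} \cdot \frac{2^{w + 3}}{w + 3} \left(1 - \frac72 \Bigl(\frac67\Bigr)^{w + 3}\right) \ge 2^w \cdot \frac{4\, w!}{(2\pi)^w (w + 3)}.
    \]
    The last fraction exceeds $5$ for $w = 18$, and it grows by a factor of more than $8$ each time $w$ increases by $2$. It is therefore larger than the right hand side of (\ref{eq: errors}). We conclude that $(-1)^g \Lambda(F_g) > 0$.
\end{proof}

\section{Proof of the Main Theorems}\label{section: proofs}

Throughout this section $g \ge 3$, and we use the notation of Subsection \ref{subsection: boundary}.

\subsection{A key lemma}

For a cone $\sigma \in \Sigma$ of dimension at least two and a class $\gamma \in \W_{2n}(V(\sigma))$, set
\[
\langle \gamma \rangle_\sigma := \frac{1}{n!}\, \epsilon_n\bigl(q_{\sigma*}(\gamma \cdot \theta_v^n)\bigr).
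\]
This is a homogeneous polynomial of degree $2n$ in $v = (x, y)$. A class $\ol z \in \W_{2g - 2}(\Acal_g')$ restricts to a class $\iota_\tau^*\ol z \in \W_{2n}(V(\tau))$, so we may define
\[
r(\ol z) := xy \cdot \langle \iota_\tau^* \ol z \rangle_\tau.
\]
The stabiliser of $\tau$ in $\GL(2, \ZZ)$ consists of the signed permutations of $x$ and $y$. By (a), it leaves $\langle \iota_\tau^*\ol z\rangle_\tau$ invariant, and so $r(\ol z) \in P_g$.

\begin{lemma}\label{lem: key}
    If $\ol z \in \W_{2g - 2}(\Acal_g')$ restricts to zero on $\Acal_g$, then $r(\ol z) \in C_g$.
\end{lemma}
\begin{proof}
    Let $\nu : \widetilde D \to \Acal_g'$ be the normalisation of $D$. It is the smooth stack of points together with a branch of $D$. By (\ref{eq: excision}), we have $\ol z = \nu_*\beta$ for some $\beta \in \W_{2g - 2}(\widetilde D)$. Whenever $\ell^2$ spans a ray of $\sigma$, the branch $D_\ell$ lifts $\iota_\sigma$ to a map $V(\sigma) \to \widetilde D$. We denote the pullback of $\beta$ under this map by $\beta_\ell$. These classes are compatible with restriction to smaller strata and with the action of $\GL(2, \ZZ)$. We abbreviate $\beta_x, \beta_y, \beta_{x \pm y}$ to $\beta_1, \beta_2, \beta_\pm$.

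    \vskip 0.5em
    The fibre product of $\iota_\tau$ and $\nu$ is the disjoint union of two copies of $V(\tau)$, one for each of its two branches, and of $V(\sigma_+)$ and $V(\sigma_-)$. The first two components have excess line bundles with classes $D_1$ and $D_2$, and the last two have no excess. The excess intersection formula gives
    \begin{align}\label{eq: excess}
    \langle \iota_\tau^* \ol z \rangle_\tau = \langle D_1 \beta_1 \rangle_\tau + \langle D_2 \beta_2 \rangle_\tau + \langle \beta_+ \rangle_{\sigma_+} + \langle \beta_- \rangle_{\sigma_-}.
    \end{align}

    By (\ref{eq: theta}), we have $\theta_v^{n + 1} = 0$ for every $v \in \ZZ^2$, and hence identically as a polynomial in $x$ and $y$. Differentiating this identity with respect to $x$ and to $y$ and using (\ref{eq: linear relation}), we get on $V(\tau)$
    \begin{align*}
    \theta_v^n \cdot \bigl(xD_1 + (x + y)D_+ + (x - y)D_-\bigr) &= 0,\\
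    \theta_v^n \cdot \bigl(yD_2 + (x + y)D_+ - (x - y)D_-\bigr) &= 0.
    \end{align*}
    After multiplying (\ref{eq: excess}) by $xy$, these two relations eliminate $D_1$ and $D_2$. The outcome is
    \begin{align}\label{eq: two cones}
    \begin{split}
    r(\ol z) = {}& \bigl\langle -y(x + y)\beta_1 - x(x + y)\beta_2 + xy\,\beta_+ \bigr\rangle_{\sigma_+}\\
    &- \bigl\langle y(x - y)\beta_1 - x(x - y)\beta_2 - xy\,\beta_- \bigr\rangle_{\sigma_-}.
    \end{split}
    \end{align}

    For a maximal cone $\sigma = \langle \ell_1^2, \ell_2^2, \ell_3^2 \rangle$ with $\ell_1 + \ell_2 + \ell_3 = 0$, consider the polynomial
    \[
    p_\sigma := \bigl\langle \ell_2\ell_3\,\beta_{\ell_1} + \ell_1\ell_3\,\beta_{\ell_2} + \ell_1\ell_2\,\beta_{\ell_3} \bigr\rangle_\sigma,
    \]
    which has degree $2n + 2 = w$. The triple $(\ell_1, \ell_2, \ell_3)$ is determined by $\sigma$ up to order and a common sign, so $p_\sigma$ depends only on $\sigma$. By (a), we have $p_{A\sigma}(Av) = p_\sigma(v)$ for all $A \in \GL(2, \ZZ)$. Every permutation of $(x, y, -x-y)$ preserves $\sigma_+$, so $p := p_{\sigma_+}$ is hexagonal. The reflection $y \mapsto -y$ exchanges $\sigma_+$ and $\sigma_-$, so $p_{\sigma_-}(x, y) = p(x, -y)$.

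    \vskip 0.5em
    Using the triples $(x, y, -x-y)$ and $(x, -y, y - x)$, we recognise the two brackets in (\ref{eq: two cones}) as $p_{\sigma_+}$ and $p_{\sigma_-}$. Hence $r(\ol z) = p(x, y) - p(x, -y) \in C_g$.
\end{proof}

\begin{proposition}\label{prop: obstruction}
    Sending $z$ to the class of $r(\ol z)$, for any pure extension $\ol z$ of $z$ to $\Acal_g'$, defines a linear map
    \[
    \rho : \W_{2g - 2}(\Acal_g) \to Q_g
    \]
    which vanishes on tautological classes.
\end{proposition}
\begin{proof}
    Pure extensions exist by (\ref{eq: excision}), and $\rho$ is well defined by Lemma \ref{lem: key}. If $z$ is a polynomial in the $\lambda$--classes, take for $\ol z$ the same polynomial on $\Acal_g'$. By (b), the Hodge bundle on $V(\tau)$ is an extension of a trivial bundle by a bundle pulled back from $\Acal_n$. Therefore $\iota_\tau^*\ol z$ is pulled back from $\Acal_n$. The fibres of $q_\tau$ have dimension $2n + 1 > n$, so $q_{\tau*}(\theta_v^n) = 0$. The projection formula now gives $r(\ol z) = 0$.
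\end{proof}

\subsection{Some lemmas on products}

On a product of two cycles, $\rho$ is governed by one number attached to each factor. Let $i \ge 1$ and $z \in \CH_{2i - 1}(\Acal_i)$, and choose an extension $\ol z$ to $\Acal_i'$. The class $o_i^*\ol z$ has dimension $i - 1$, and we set
\[
e(z) := \epsilon_{i - 1}(o_i^* \ol z).
\]

\begin{lemma}\label{lem: e}
    We have $e(z) = \frac{4i}{|B_{2i}|}\, \epsilon_i(\lambda_{i - 1} \cdot z)$. In particular, $e(z)$ is independent of $\ol z$, and
    \[
    e(h_i) = 2(4^i - 1).
    \]
\end{lemma}
\begin{proof}
    Let $\widetilde\Acal_i$ be a resolution of the perfect cone compactification which is an isomorphism over $\Acal_i'$, and extend $\ol z$ to a cycle $\widetilde z$ on it. Choose $\widetilde\Acal_{i - 1}$ so that $o_i$ extends to $\widetilde o : \widetilde\Acal_{i - 1} \to \widetilde\Acal_i$. By Theorem \ref{thm: EvdG}, the difference
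    \[
    \lambda_i - \frac{|B_{2i}|}{4i}\, \widetilde o_*[\widetilde\Acal_{i - 1}]
    \]
    is represented by a cycle supported in torus rank at least two. By Theorem \ref{thm: vanishing}, it is annihilated by $\lambda_{i - 1}$. Multiplying by $\lambda_{i - 1} \cdot \widetilde z$ and integrating yields
    \[
    \epsilon_i(\lambda_{i - 1} \cdot z) = \frac{|B_{2i}|}{4i} \int_{\widetilde\Acal_{i - 1}} \widetilde o^*\lambda_{i - 1} \cdot \widetilde o^*\widetilde z.
    \]
    The Hodge bundle pulls back under $\widetilde o$ to the sum of the Hodge bundle of $\widetilde\Acal_{i - 1}$ and a trivial line bundle, so the integral is $e(z)$. The value of $e(h_i)$ follows from Theorem \ref{thm: FP}.
\end{proof}

\begin{lemma}\label{lem: product}
    Let $i + j = g$ with $i, j \ge 1$, and let $z_1 \in \CH_{2i - 1}(\Acal_i)$ and $z_2 \in \CH_{2j - 1}(\Acal_j)$. Then
    \[
    \rho\bigl(\pi_*(z_1 \times z_2)\bigr) = e(z_1)\, e(z_2)\, \bigl(x^{2i - 1}y^{2j - 1} + x^{2j - 1}y^{2i - 1}\bigr).
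    \]
\end{lemma}
\begin{proof}
    The product map extends to the perfect cone compactifications; see \cite{SB} and \cite[Section 1]{CMOP}. The preimage of $\Acal_g'$ is the open substack $U \subset \Acal_i' \times \Acal_j'$ where the two torus ranks add up to at most two. We get a proper map $\pi : U \to \Acal_g'$, and we take $\ol z := \pi_*\bigl((\ol z_1 \times \ol z_2)|_U\bigr)$ as our extension.

    \vskip 0.5em
    The monodromy cone of a product is the direct sum of the monodromy cones of its factors. Consequently, the branches of $D$ at $\pi(u)$ pull back, with multiplicity one, to the branches of the boundary of $U$ at $u$. By (b), the fibre product $V(\tau) \times_{\Acal_g'} U$ is thus the stack of points of $U$ with an ordered pair of distinct oriented branches. It is smooth of dimension $\dim U - 2$, so $\iota_\tau^*\ol z$ is the sum of the pushforwards of the restrictions of $\ol z_1 \times \ol z_2$ to its components. We distinguish these according to the factors from which the two branches come.

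    \vskip 0.5em
    \textit{Case i)} Both branches come from the same factor, say from $\Acal_i'$. The extension classes $u_1$ and $u_2$ then lie in the abelian part of that factor, which has dimension $i - 2$. So $\theta_v$ is pulled back from $\Xcal_{i - 2}$, and $\theta_v^{i - 1} = 0$ by (\ref{eq: theta}). Since $n \ge i - 1$, there is no contribution.

    \vskip 0.5em
    \textit{Case ii)} The first branch comes from $\Acal_i'$ and the second from $\Acal_j'$. Both torus ranks are then equal to one, and the component is $\Xcal_{i - 1} \times \Xcal_{j - 1}$. The abelian part is a product, with $u_1$ in the first factor and $u_2$ in the second. Thus $\theta_v = x^2\theta' + y^2\theta''$, where $\theta'$ and $\theta''$ are the theta classes of the factors. As $n = (i - 1) + (j - 1)$, the first identity in (\ref{eq: theta}) gives
    \[
    \frac{\theta_v^n}{n!} = x^{2i - 2}y^{2j - 2} \cdot \frac{(\theta')^{i - 1}}{(i - 1)!} \cdot \frac{(\theta'')^{j - 1}}{(j - 1)!}.
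    \]
    By the second identity in (\ref{eq: theta}), the last two factors are the classes of the zero sections. The contribution to $\langle \iota_\tau^*\ol z\rangle_\tau$ is therefore
    \[
    x^{2i - 2}y^{2j - 2}\, \epsilon_n\bigl(\pi_*(o_i^*\ol z_1 \times o_j^*\ol z_2)\bigr) = x^{2i - 2}y^{2j - 2}\, e(z_1)\, e(z_2),
    \]
    where we have used (\ref{eq: multiplicative}).

    \vskip 0.5em
    \textit{Case iii)} The first branch comes from $\Acal_j'$ and the second from $\Acal_i'$. This is the previous case with $x$ and $y$ exchanged.

    \vskip 0.5em
    Adding the contributions and multiplying by $xy$ proves the lemma.
\end{proof}

\subsection{The class \texorpdfstring{$[\Hcal_g] \notin \RH^\bullet(\Acal_g)$ for $g = 6$ and $g \ge 8$}{of the hyperelliptic locus}}

We can now evaluate the obstruction on the hyperelliptic locus.

\begin{proposition}\label{prop: hyperelliptic}
    For all $g \ge 3$, we have in $Q_g$
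    \[
    \rho\bigl(\lambda_1 \cdot [\Hcal_g]\bigr) = \frac{F_g}{(2g + 1)\,(2g - 2)!}.
    \]
\end{proposition}
\begin{proof}
    Lemma \ref{lem: e} and Lemma \ref{lem: product} give
    \begin{align}\label{eq: rho of products}
    \rho\bigl(\pi_*(h_i \times h_j)\bigr) = 4\,(4^i - 1)(4^j - 1)\,\bigl(x^{2i - 1}y^{2j - 1} + x^{2j - 1}y^{2i - 1}\bigr).
    \end{align}
    Substituting this in Lemma \ref{lem: CH}, whose coefficients are symmetric in $i$ and $j$, we obtain
    \[
    \rho(\lambda_1 \cdot h_g) = \frac{4}{2g + 1} \sum_{i + j = g} ij \binom{2g + 2}{2i + 1} (4^i - 1)(4^j - 1)\, x^{2i - 1}y^{2j - 1}.
    \]
    It remains to note that $h_g = (2g + 2)!\,[\Hcal_g]$ and that
    \[
    4ij \binom{2g + 2}{2i + 1} = \frac{(2g + 2)!}{(2g - 2)!} \cdot \frac{1}{(2i + 1)(2j + 1)} \binom{2g - 2}{2i - 1}. \qedhere
    \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
    Suppose that $[\Hcal_g] \in \RH^\bullet(\Acal_g)$. Then $\lambda_1 \cdot [\Hcal_g] \in \W_{2g - 2}(\Acal_g)$ is tautological as well, so it lies in the kernel of $\rho$ by Proposition \ref{prop: obstruction}. By Proposition \ref{prop: hyperelliptic}, this means that $F_g$ is zero in $Q_g$, which contradicts part $ii)$ of Theorem \ref{thm: non-vanishing}.
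\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: products}]
    By (\ref{eq: rho of products}), for $i + j = g$ and $i \le j$ the map $\rho$ sends $[\Hcal_i \times \Hcal_j] = [\Hcal_j \times \Hcal_i]$ to a non--zero multiple of $M_{i, j}$. The first assertion follows from Proposition \ref{prop: obstruction} and part $i)$ of Theorem \ref{thm: non-vanishing}. The $M_{i, j}$ span $P_g$, so $\rho$ maps the span of these classes onto $Q_g$. Since $\rho$ vanishes on tautological classes, the second assertion follows from Lemma \ref{lem: Q}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: ci}]
    Suppose that modular forms of weights $k_1, \dots, k_c$ cut out such a union. Their zero scheme has the expected codimension, so $k_1 \cdots k_c\, \lambda_1^c$ is a sum of classes of components of the preimage of $\Hcal_g$, with positive coefficients. Each component maps onto $\Hcal_g$ under the finite \'etale map $\Acal_g(N) \to \Acal_g$. Pushing forward shows that $[\Hcal_g]$ is a multiple of $\lambda_1^c$, contrary to Theorem \ref{thm: main}.
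\end{proof}

\end{document}
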